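\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\cub}{\mathfrak u}
\newcommand{\dist}{\mathfrak d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sK}{\mathsf K}
\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}

\title[Shock development and vanishing viscosity]{Shock development in 1D conservation laws:\\Vanishing viscosity}
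\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We justify the vanishing viscosity limit for 1D systems of conservation laws across the formation of a nondegenerate shock, and on a subsequent time interval that does not shrink with the viscosity $\nu$. The viscous solution equals the inviscid solution, corrected by a traveling wave at the shock, up to a uniform error of the sharp order $\nu^{1/4}$. We also obtain the sharp rate $\nu^{1/p}$ in $L^p$ for $p\ge 4/3$ (locally if $p<2$), and we show that one explicit solution of viscous Burgers governs the passage from cusp to shock. The data may be large and the viscosity degenerate. In particular, the results apply to the Navier--Stokes--Fourier equations.
\end{abstract}

\maketitle

\section{Introduction}

Let $\psi^\nu$ solve the $N\times N$ system
\begin{equation}\label{eq:main}
\p_t\psi^\nu+\p_xf(\psi^\nu)=\nu\,\p_x[B(\psi^\nu)\p_x\psi^\nu],\qquad \psi^\nu(t_0,\cdot)=\mathring\psi,
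\end{equation}
on the line, with small viscosity $\nu$ and smooth data independent of $\nu$. The guiding example is the Navier--Stokes--Fourier system for an ideal gas,
\begin{equation}\label{eq:NSF}
\begin{gathered}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+\mathsf p)_x=\nu(\mu u_x)_x,\\
\mathsf E_t+((\mathsf E+\mathsf p)u)_x=\nu(\mu uu_x+\kappa\theta_x)_x,
\end{gathered}
\end{equation}
whose coefficients $\mu,\kappa>0$ may depend on the state.

The inviscid solution $\psi^0$ typically steepens into a cusp at some time, which we take to be $t=0$. A shock of strength $\sqrt t$ then grows out of the cusp. Anderson, Chaturvedi, and Graham \cite{ACG2} described the limit $\nu\to0$ up to the time of the cusp, and they left the ensuing period of \emph{shock development} open. Wang, Yang, and Zhang \cite{WYZ} recently treated this period for the Burgers equation, and they left systems open. We answer the following question.
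\begin{quote}
\emph{Does the viscous solution of a system continue to follow the inviscid solution once a shock is born, and with what accuracy?}
\end{quote}

\begin{theorem}[Informal]
Under standard structural conditions, there is $\tau>0$ independent of $\nu$ such that $\psi^\nu$ exists on $[t_0,\tau]\times\R$. It lies within $C\nu^{1/4}$ of $\psi^0$, once the shock is replaced by its viscous profile.
\end{theorem}
\noindent
The precise statements are Theorem~\ref{thm:main} and Corollaries~\ref{cor:Lp} and~\ref{cor:univ}.

\subsection{Setup}
The state ranges over an open convex set $\cV\subset\R^N$, on which $f$ and $B$ are smooth. Primes denote derivatives in the state.
\begin{enumerate}[label=(H\arabic*),series=hyp]
\item\label{H1} The matrix $A=f'$ has distinct real eigenvalues $\lambda_j$. There is an entropy $\eta$ such that $S=\eta''$ is positive definite and $SA$ is symmetric.
\item\label{H2} The range of $B$ is a fixed subspace $\cV_{\rm par}$, and $\langle SB\xi,\xi\rangle\ge c_0|B\xi|^2$ with $c_0>0$ locally uniform in $\cV$.
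\item\label{H3} The data $\mathring\psi$ are smooth and constant near $\pm\infty$. We have $t_0<0$, and on $[t_0,0]\times\R$ the inviscid solution $\psi^0$ takes values in a compact subset of $\cV$ and is smooth except at the origin.
\end{enumerate}
We write $l_j,r_j$ for dual bases of left and right eigenvectors. The eigenvalues are not ordered: $\lambda_1$ denotes the family that forms the shock. For $x\neq0$, let $\cub(t,x)$ be the unique root of
\[
x=t\cub-\cub^3
\]
whose sign is opposite to that of $x$, and set $\dist=(3\cub^2-t)^{1/2}$. We assume that the cusp is nondegenerate. After a Galilean transformation, an affine change of state, and a dilation of $x$, this takes the following form.
\begin{enumerate}[resume*=hyp]
\item\label{H4} We have $\lambda_1(0)=0$, $r_j(0)=e_j$, and $\lambda_1'(0)e_1=1$. Near the origin, for $t\le0$ and $i+k\le5$,
\[
|\p_t^i\p_x^k(\psi^0-\cub e_1)|\le C\dist^{2-2i-3k}.
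\]
\end{enumerate}
This is the leading order of the complete expansion assumed in \cite{ACG2}, which is verified for an open set of data in \cite{ACG1}. Our last hypothesis is not made in \cite{ACG2}. It is customary in the theory of viscous shocks \cite{SK,MZ,GMWZ}.
\begin{enumerate}[resume*=hyp]
\item\label{H5} We have $Br_j\ne0$ throughout $\cV$ for every $j$. Moreover, $A(0)\xi\notin\cV_{\rm par}$ for every nonzero $\xi\in\ker B(0)$.
\end{enumerate}
This holds whenever $B$ is invertible. It also holds for \eqref{eq:NSF}, where $\ker B$ consists of variations of $\rho$ at fixed $u$ and $\theta$. Such a variation changes the pressure but not the velocity, so it is neither an entropy wave nor a sound wave. It also changes the mass flux, because $|u|$ is the sound speed in the frame of \ref{H4}.

Let $B_{jk}=l_jBr_k$. Since $l_j$ is a positive multiple of $r_j^\top S$, \ref{H2} and \ref{H5} give $B_{jj}>0$. We rescale $\nu$ so that $B_{11}(0)=1$.

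\subsection{Shock layers}
In Proposition~\ref{prop:inv} we continue $\psi^0$ for a short time as a weak solution with a single Lax shock $x=s(t)$. Its one-sided limits are $\psi_\pm(t)=\mp\sqrt t\,e_1+O(t)$. In Lemma~\ref{lem:profile} we join these by a viscous profile $P(t,z)$:
\begin{equation}\label{eq:profile}
B(P)\p_zP=f(P)-f(\psi_-)-\dot s\,(P-\psi_-),\qquad P(t,\pm\infty)=\psi_\pm(t).
\end{equation}
When $|t|\ls\nu^{1/2}$, the shock is too weak to carry such a layer. The relevant object is then Il'in's solution \cite{Ilin} of $\mathcal U_T+\mathcal U\mathcal U_Z=\mathcal U_{ZZ}$, namely
\begin{equation}\label{eq:Ilin}
\mathcal U(T,Z)=-2\,\p_Z\log\int_\R\exp\Bigl(-\frac{\xi^4}8+\frac{T\xi^2}4-\frac{Z\xi}2\Bigr)\,d\xi .
\end{equation}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Assume \ref{H1}--\ref{H5}. There exist $\tau,\bar\nu,C>0$ such that for all $\nu\in(0,\bar\nu]$, \eqref{eq:main} has a smooth solution on $[t_0,\tau]\times\R$. It satisfies $|\psi^\nu-\psi^0|\le C\nu^{1/4}$ for $t\le0$. For $0<t\le\tau$, there is a shift $X(t)$ with $|X(t)|\le C\nu t^{-1/2}$ such that
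\begin{equation}\label{eq:composite}
\Bigl|\psi^\nu(t,x)-\psi^0(t,x)+\psi_\pm(t)-P\Bigl(t,\frac{x-s(t)-X(t)}\nu\Bigr)\Bigr|\le C\nu^{1/4}
\end{equation}
where $\pm(x-s(t))>0$. In particular,
\begin{equation}\label{eq:pointwise}
|\psi^\nu-\psi^0|(t,x)\le C\nu^{1/4}+C\sqrt t\,\exp\Bigl(-\frac{\sqrt t\,|x-s(t)|}{2\nu}\Bigr).
\end{equation}
\end{theorem}

For Burgers, \eqref{eq:pointwise} is the main estimate of \cite{WYZ}. To our knowledge, it is new for systems, and for \eqref{eq:NSF} so is the convergence itself past the time of formation.

\begin{corollary}\label{cor:Lp}
Assume \ref{H1}--\ref{H5}. For each $p\in[2,\infty)$ there is $C_p$ such that for $\nu\le\bar\nu$,
\[
C_p^{-1}\nu^{1/p}\le\sup_{t_0\le t\le\tau}\|\psi^\nu(t)-\psi^0(t)\|_{L^p(\R)}\le C_p\nu^{1/p}.
\]
For $p\in[4/3,2)$, the same holds on each bounded open interval containing $s(\tau)$.
\end{corollary}

\begin{corollary}\label{cor:univ}
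Assume \ref{H1}--\ref{H5}. As $\nu\to0$,
\[
\nu^{-1/4}\psi^\nu(\nu^{1/2}T,\nu^{3/4}Z)\to\mathcal U(T,Z)\,e_1
\]
locally uniformly in $(T,Z)\in\R^2$. Consequently, the exponent $1/4$ in Theorem~\ref{thm:main} is sharp.
\end{corollary}

Three limitations should be noted. We do not know how to remove \ref{H5}, which excludes gases without heat conduction. We do not construct approximations of arbitrary order, as \cite{ACG2} does for $t\le0$. Finally, for $1\le p<4/3$ we obtain only the local bound $\nu^{3/4}$, whereas the scalar theory \cite{TT} suggests the rate $\nu\log(1/\nu)$ in $L^1$.

\subsection{Related work}

\subsubsection{Inviscid development}
The construction of a shock from a cusp goes back to Lebaud \cite{Lebaud}; see also \cite{BDSV}. General systems are treated by Ding and Yin \cite{DY} for small data, and by Yin and Zhu \cite{YZ} for simple waves and their perturbations. We need bounds on second derivatives under \ref{H4} alone, so we give a separate construction based on John's decomposition \cite{John}.

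\subsubsection{Vanishing viscosity}
Convergence for data of small total variation is known for artificial viscosity \cite{BB} and for barotropic gases \cite{CKV}. Shocks of fixed strength with prepared data are treated in \cite{GX,Rousset,GMWZ}. For scalar equations, the viscous structure near a cusp is studied in \cite{Ilin,DE,CG,BCS,WYZ}. For systems it is determined in \cite{ACG2} when $t\le0$, and we use the scaling and the normal form found there.

\subsubsection{Stability of weak shocks}
Our energy estimate combines three known devices. Weights for transverse waves are due to Goodman \cite{Goodman}. Compensating functions are due to Kawashima and Shizuta \cite{SK}, and were joined with Goodman's weights in \cite{HZ,MZ}. The use of a shift together with a sharp Poincar\'e inequality in the layer comes from Kang, Vasseur, and Wang \cite{KV,KVW}; see \cite{KMV} for general systems. The task here is to make these devices work uniformly as the shock strength tends to zero and the surrounding gradient blows up.

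\subsection{Organization}
Section~\ref{sec:overview} fixes notation and explains the strategy. We construct the inviscid shock in Section~\ref{sec:inviscid}, the viscous profiles in Section~\ref{sec:profiles}, and an approximate solution in Section~\ref{sec:approx}. Section~\ref{sec:closure} contains the energy estimate. In Section~\ref{sec:limit} we locate the viscous shock and prove the main results.

\section{Proof overview}\label{sec:overview}

\subsection{Notation}
We set $s=0$ for $t\le0$, $c=\dot s$, and $y=x-s(t)$. From now on $\cub$ and $\dist$ are evaluated at $(t,y)$, and time derivatives are taken at fixed $y$. Subscripts $\pm$ denote limits at $y=0\pm$, and $[g]=g_+-g_-$. Direct calculation gives $\dist\asymp|t|^{1/2}+|y|^{1/3}$ and
\begin{equation}\label{eq:cubic}
\cub_y=-\dist^{-2},\quad \cub_{yy}=-6\cub\dist^{-6},\quad (\p_t+\cub\p_y)\cub=0,\quad (\p_t+\cub\p_y)\dist^2=-1.
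\end{equation}
For $t\ge0$ we have $|\cub|\asymp\dist$ and $\cub_\pm=\mp\sqrt t$. The viscous scales are measured by
\[
\delta=\max(|t|,\nu^{1/2})^{1/2},\qquad D=\delta+|y|^{1/3},\qquad \beta=\delta^{-5/3}+\nu^{1/2}\delta^{-4}.
\]
Note that $\int\beta\,dt\ls1$ and $1+\delta^{-1}+\nu\delta^{-6}\ls\beta$.

Let $t_1=T_1\nu^{1/2}$ with $T_1\ge1$ a large constant. We call $[t_0,-\nu^{1/2}]$, $[-\nu^{1/2},t_1]$, and $[t_1,\tau]$ the \emph{early}, \emph{middle}, and \emph{late} periods. In the late period $\delta=\sqrt t$, and we set
\[
\zeta=\delta y/\nu,\qquad E=e^{-|\zeta|/4},\qquad \cL=\nu^{-1}\delta^2E .
\]
Thus $\cL$ bounds the gradient of the shock layer, and $\int\cL\,dy\asymp\delta$. Since $|y|\delta^{-3}=\nu\delta^{-4}|\zeta|$, one factor of $E$ absorbs any power of $\zeta$ or $D/\delta$. Before the late period, $E=\cL=0$.

Implicit constants do not depend on $\nu$ or on the choice of a small $\tau$. Until $T_1$ is fixed in Proposition~\ref{prop:energy}, they depend on $T_1$ only in the middle period. We write $o(1)$ for quantities that become small when $T_1$ is large, $\tau$ is small, and then $\nu$ is small. In the late period, these include positive powers of $\delta$ and of $\nu\delta^{-4}$. The symbol $c_0$ denotes small positive constants, and $\|\cdot\|$ is the norm of $L^2_y$.

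\subsection{The approximate solution}
The shock emits waves of limited regularity along the other characteristics. This makes expansions of high order cumbersome, so we use a single approximation of low order. It is the sum of the viscous Burgers solution, the difference between the true shock profile and the Burgers profile, and the difference between $\psi^0$ and the cubic. The last of these is mollified. The leading residual then cancels in the shocking component, and what remains is carried away by the transverse characteristics.

\subsection{Closure}
We show that the error $V$ is $O(\nu^{3/4})$ in $L^2$, as are $\nu V_y$ and $\nu^2V_{yy}$. This is exactly enough to control the quadratic terms for a time of order one, and it gives $V=O(\nu^{1/4})$ pointwise. We therefore cannot afford any growth over the period $t_1\le t\le\tau$, but two effects act at the nonintegrable rate $1/t$.

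The first is compression by the outer flow. We cancel it with the bounded weight $\exp(-t/\cub^2)$, which exists because each characteristic is absorbed by the shock before it can be compressed by more than a fixed factor. The second is the shift $X$, which is needed in the layer but displaces the outer flow as well. We cancel it by subtracting $X\cub_y$ from the shocking component of $V$.

\subsection{The shift}
The energy estimate alone gives $|X|\ls\nu^{3/4}\delta^{1/2}$, which can far exceed the layer width $\nu/\delta$. We improve it afterward by estimating a primitive of $\psi^\nu-\psi^0$ along inviscid characteristics.

\section{Inviscid shock development}\label{sec:inviscid}

We normalize $\lambda_1'r_1=1$ near $0$ and write $L_j=\p_t+(\lambda_j-c)\p_y$.

\begin{proposition}\label{prop:inv}
There are $\tau_0>0$, $s\in C^{1,1}([t_0,\tau_0])$, and a continuation of $\psi^0$ to a weak solution on $[t_0,\tau_0]\times\R$ with the following properties. It has a Lax shock of the family $\lambda_1$ along $\{y=0,\ t>0\}$, is locally Lipschitz away from the closure of this curve, and is smooth for $|y|\ge1/2$. For $0<|y|\le3$, the remainder $\phi=\psi^0-\cub e_1$ satisfies
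\begin{equation}\label{eq:inv}
\begin{gathered}
|\phi|\ls\dist^2,\qquad |\phi_y|\ls\dist^{-1},\qquad |\phi_t|+|L_1\psi^0|\ls1,\\
|\phi_{yy}|\ls\dist^{-4}+\mathfrak z,\qquad |\phi_{ty}|\ls\dist^{-3}+\mathfrak z,
\end{gathered}
\end{equation}
where $\mathfrak z(t,\cdot)$ is a nonnegative measure of uniformly bounded mass.
\end{proposition}

For a smooth solution $\psi$, let $w_j=l_j(\psi)\psi_y$ and $w_\perp=(w_2,\dots,w_N)$. Then $L_1\psi=O(|w_\perp|)$, and John's equations \cite{John} read
\begin{equation}\label{eq:John}
L_jw_j=\sum_{k,l}\gamma_{jkl}(\psi)w_kw_l,\qquad \gamma_{111}=-1,\qquad \gamma_{j11}=0\ \ (j\ge2).
\end{equation}
At a weak shock, let $\bar\lambda_j$ and $\bar l_j$ be the eigenvalues and left eigenvectors of the average of $A$ over the segment from $\psi_-$ to $\psi_+$. The Rankine--Hugoniot conditions state that
\begin{equation}\label{eq:RH}
\bar l_j[\psi]=0\ \ (j\ge2),\qquad c=\bar\lambda_1=\tfrac12\bigl(\lambda_1(\psi_+)+\lambda_1(\psi_-)\bigr)+O(|[\psi]|^2).
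\end{equation}
Differentiating $[f]=c[\psi]$ in time and applying $\bar l_j$, we find
\begin{equation}\label{eq:RH1}
\sum_k\bigl[(\lambda_k-c)^2w_k\,\bar l_jr_k\bigr]=0\ \ (j\ge2),\qquad \bar l_jr_k(\psi_\pm)=\delta_{jk}+O(|[\psi]|).
\end{equation}
These relations determine the outgoing traces of $w_\perp$ from the incoming traces of $w$.

\begin{proof}[Proof of Proposition~\ref{prop:inv}]
\emph{Step 1: The cusp.}
Let $t\le0$ and $j\ge2$. Near the origin, $w_j=-\lambda_j^{-1}l_j(\psi^0)\psi^0_t$ and $l_j(\psi)e_1=O(|\psi|)$. So \ref{H4} gives $w_j=O(1)$ and $\p_tw_j=O(\dist^{-2})$, and then \eqref{eq:John} gives $\p_xw_j=O(\dist^{-2})$. In particular, \eqref{eq:inv} holds for $t\le0$. Writing $w^0=w(0,\cdot)$, we see that $w^0_\perp$ has bounded variation. Also $w_1^0-\cub_x=O(\dist^{-1})$, with derivative $O(\dist^{-4})$.

\emph{Step 2: Shocks of positive strength.}
Fix a small $\vartheta>0$. At time $\vartheta$, place a shock at $x=0$ with $\psi_-=\sqrt\vartheta e_1$ and with $\psi_+=-\sqrt\vartheta e_1+O(\vartheta)$ on the Hugoniot curve. On each side, define data by solving $\psi_x=\sum w_jr_j(\psi)$ outward from $\psi_\pm$ with
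\[
w_1=\cub_x(\vartheta,x)+\chi_\vartheta\cdot\bigl(w_1^0-\cub_x(0,x)\bigr),\qquad w_\perp=\chi_\vartheta w_\perp^0 .
\]
Here $\chi_\vartheta$ is a cutoff that vanishes for $|x|\le\vartheta^{3/2}$ and equals $1$ for $|x|\ge2\vartheta^{3/2}$. We alter the outgoing components of $w_\perp$ in a tiny neighborhood of the shock to meet the compatibility conditions of all orders. By \eqref{eq:RH1}, the required values are bounded. The required higher derivatives can be attained at arbitrarily small cost in total variation. The data converge uniformly to $\psi^0(0,\cdot)$ as $\vartheta\to0$, and they satisfy
\begin{equation}\label{eq:inv-data}
|\psi-\cub e_1|\ls\dist^2,\quad |w_1-\cub_y|\ls\dist^{-1},\quad |\p_yw_1-\cub_{yy}|\ls\dist^{-4},\quad |w_\perp|+\int|\p_yw_\perp|\,dy\ls1 .
\end{equation}

By the local theory of shocks \cite{LY}, there is a piecewise smooth solution. It persists as long as it stays small and bounded in $C^1$ on each side, and the Lax inequalities remain uniform. We consider it in the trapezoid $\{\vartheta\le t\le\tau_0,\ |x|\le2r-\lambda_*t\}$, where $\lambda_*$ exceeds all characteristic speeds. We claim that \eqref{eq:inv-data} persists there if $r$ and $\tau_0$ are small, independently of $\vartheta$.

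As a bootstrap, assume that $|w_\perp|\le K$ and that the first three quantities in \eqref{eq:inv-data} are at most $\dist^{3/2}$, $\dist^{-3/2}$, and $\dist^{-9/2}$. Then $\lambda_1(\psi_\pm)-c\sim\mp\sqrt t$, so the Lax inequalities hold. Backward $L_1$-characteristics avoid the shock. The other characteristics are transverse to the lines $y=\text{const}$ and cross the shock at most once.

\emph{Step 3: First derivatives.}
For $j\ge2$, \eqref{eq:John} and \eqref{eq:RH1} give
\[
|L_jw_j|\ls(\dist^{-2}+K)K,\qquad |[w_j]|\ls\sqrt t\,(1+K).
\]
Since $\dist^{-2}\ls|y|^{-2/3}$, the change in $w_j$ along a characteristic tends to zero with $\tau_0$. This improves the bound on $w_\perp$ if $K$ is twice the initial bound. We now fix $K$.

Let $\lambda=\lambda_1(\psi)$, so $|\lambda|\asymp\dist$. Because $L_1\psi=O(1)$, both $\psi$ and $\lambda$ change by $O(t)=O(\dist^2)$ along a backward $L_1$-characteristic. Hence $\dist$ is constant along it up to a bounded factor, and $\psi=\lambda e_1+O(\dist^2)$. The function $\Xi=x-t\lambda+\lambda^3$ is initially $O(\dist^4)$, and $L_1\Xi=(3\lambda^2-t)L_1\lambda=O(\dist^2)$. Therefore
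\[
O(\dist^4)=\Xi=s+(\lambda-\cub)\,\dist^2\bigl(1+O(\dist^{1/2})\bigr),\qquad\text{so}\qquad |\lambda-\cub|\le2|s|\dist^{-2}+C\dist^2 .
\]
At the shock $\dist^2=2t$, and \eqref{eq:RH} yields $|\dot s|\le|s|/t+Ct$. Thus $s=O(t^2)$, $c=O(t)$, and $\psi=\cub e_1+O(\dist^2)$.

Next let $\varkappa=-1/w_1\asymp\dist^2$. By \eqref{eq:John},
\[
L_1\varkappa=-1+J,\qquad J=\varkappa\,\gamma^{(1)}(\psi)w_\perp+\varkappa^2\gamma^{(2)}(\psi)(w_\perp,w_\perp)=O(\dist^2),
\]
with smooth coefficients $\gamma^{(1)},\gamma^{(2)}$. As $L_1(3\lambda^2-t)=-1+O(\dist)$, we obtain $\varkappa=\dist^2+O(\dist^3)$. That is, $w_1=\cub_y+O(\dist^{-1})$. The first line of \eqref{eq:inv} follows, using the equation for $\phi_t$. In particular $\dot\psi_\pm=\mp(4t)^{-1/2}e_1+O(1)$, and differentiating $c=\bar\lambda_1$ gives $\dot c=O(1)$.

\emph{Step 4: Second derivatives.}
Let $z_j=\p_tw_j$ for $j\ge2$. By \eqref{eq:John}, $\p_yw_\perp=O(\dist^{-2}+|z|)$ and $\p_tw_1=O(\dist^{-4})$. We differentiate \eqref{eq:John} and \eqref{eq:RH1} in time and use $\psi_t=O(\dist^{-1})$. This gives
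\begin{equation}\label{eq:z}
\bigl|\p_t|z_j|+\p_y\bigl((\lambda_j-c)|z_j|\bigr)\bigr|\ls\dist^{-2}|z|+\dist^{-4},\qquad |[z_j]|\ls\sqrt t\,|z_\pm|+t^{-1/2}.
\end{equation}
Multiply the $j$th inequality by
\begin{equation}\label{eq:Goodman}
\exp\bigl(-\sgn\lambda_j(0)\,(My^{1/3}+\sgn y)\bigr),
\end{equation}
with $M$ large and then $r$ so small that $Mr^{1/3}\le1$. The derivative of this weight absorbs $\dist^{-2}|z|$, and its jump controls the traces $z_\pm$. The sides of the trapezoid are outflow boundaries. Since $\iint\dist^{-4}\ls\int t^{-1/2}\,dt$, summation in $j$ yields
\[
\sup_t\int|z|\,dy+\iint\dist^{-2}|z|\,dy\,dt+\int|z_\pm|\,dt\ls1 .
\]
Now integrate \eqref{eq:z} over the region between the shock and a backward $L_1$-characteristic. As $\lambda_j\neq\lambda_1$, we find $\int|z|\,dt\ls1$ along the characteristic, and hence $\int|\p_yw_\perp|\,dt\ls1$. Using $\varkappa\lambda_y=-1+O(\dist^2)$ and $\varkappa_y=O(\dist^{-1})$, we compute
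\[
L_1(\varkappa\varkappa_y)=(J-1-\varkappa\lambda_y)\varkappa_y+\varkappa J_y=O\bigl(\dist+\dist^4|\p_yw_\perp|\bigr).
\]
So the initial relation $\varkappa\varkappa_y=-6\lambda+O(\dist^2)$ persists. Thus $\p_yw_1=\varkappa^{-2}\varkappa_y=\cub_{yy}+O(\dist^{-4})$, which closes the bootstrap. Differentiating $\psi_y=\sum w_jr_j$ gives the second line of \eqref{eq:inv} with $\mathfrak z=|z|$.

\emph{Step 5: The limit.}
By Arzel\`a--Ascoli, a subsequence converges as $\vartheta\to0$, and the bounds pass to the limit. The limit attains the data $\psi^0(0,\cdot)$ because $|\psi_t|\ls t^{-1/2}$. For small $\tau_0$, these data also generate a classical solution in $\{|x|\ge r/2+\lambda_*t\}$. The two solutions agree on their overlap by uniqueness of Lipschitz solutions.
\end{proof}

\section{The viscous profiles}\label{sec:profiles}

\subsection{The Burgers profile}
Let $U(t,y)=\nu^{1/4}\mathcal U(\nu^{-1/2}t,\nu^{-3/4}y)$, which solves $U_t+UU_y=\nu U_{yy}$ by the Cole--Hopf transform. In the late period, set
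\[
P_0=-\delta\tanh(\zeta/2),\qquad \pi_0=P_0-\cub_\pm\quad\text{for }\pm y>0 .
\]
At earlier times set $P_0=\pi_0=0$. Define $\varrho=U-\cub-\pi_0$. The following asymptotics are classical in nature \cite{Ilin,CG}.

\begin{lemma}\label{lem:Burgers}
For all $i,k\ge0$ and $y\neq0$,
\[
|\p_t^i\p_y^k\varrho|\ls\nu D^{-3-2i}\bigl(D^{-3k}+(\delta/\nu)^kE^2\bigr),
\]
provided $|y|\ge\nu^{3/4}$ in the middle period. In the middle period, $|\p_t^i\p_y^kU|\ls D^{1-2i-3k}$ everywhere.
\end{lemma}

\begin{proof}
The estimates are invariant under $(t,y,\nu,U)\mapsto(\alpha^2t,\alpha^3y,\alpha^4\nu,\alpha U)$. So we may assume that $D=1$, and by compactness that $\nu$ is small. We have
\[
U=-2\nu\,\p_y\log\int e^{-\Phi/2\nu}\,d\xi,\qquad \Phi=\tfrac14\xi^4-\tfrac12t\xi^2+y\xi .
\]
Away from $(t,y)=(1,0)$, the phase has a unique nondegenerate global minimum at $\xi=\cub$. Laplace's method gives $U=\cub+O(\nu)$ with all derivatives. In the late period $|\zeta|\gtrsim\nu^{-3/4}$ there, so $\pi_0$ is negligible.

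Near $(1,0)$, which occurs only in the late period, there are two nondegenerate minima $\xi_\pm(t,y)$ with values $\Phi_\pm$. Here $\xi_\pm=\cub$ for $\pm y>0$. The integral equals $\nu^{1/2}\sum_\pm b_\pm e^{-\Phi_\pm/2\nu}$, where $\log b_\pm$ is smooth in $(t,y)$ uniformly in $\nu$. For $y>0$, it follows that
\[
U=\xi_++O(\nu)+\frac{\xi_--\xi_++O(\nu)}{1+e^{\Omega}},\qquad \Omega=\frac{\Phi_--\Phi_+}{2\nu}+\log\frac{b_+}{b_-}.
\]
By symmetry $\Omega$ is odd in $y$, so $\Omega=\zeta(1+O(y+\nu))$. Also $\xi_--\xi_+=2\delta+O(y)$ and $\pi_0=2\delta/(1+e^\zeta)$. Hence $\varrho=O(\nu)+O(\nu E^2)$. The error terms above are uniformly smooth, so each $y$-derivative costs a factor $1/\nu$ in the second term only, and $t$-derivatives cost nothing. The case $y<0$ is symmetric.
\end{proof}

\subsection{The shock profile}
We use the center manifold reduction of Pego \cite{Pego}. This is the only place where the second part of \ref{H5} is needed.

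\begin{lemma}\label{lem:profile}
After decreasing $\tau_0$, \eqref{eq:profile} has a solution for each $t\in(0,\tau_0]$ such that for $i\le1$, $k\le5$, and $\pm z>0$,
\[
\Bigl|\p_t^i\p_z^k\Bigl(P-\psi_\pm+\sqrt t\,\bigl(\tanh(\sqrt t\,z/2)\mp1\bigr)e_1\Bigr)\Bigr|\ls t^{1-i+k/2}e^{-\sqrt t|z|/2}.
\]
\end{lemma}

\begin{proof}
Consider $B(P)P_z=f(P)-cP-\mathsf f$ with parameters $(c,\mathsf f)$ near $(0,f(0))$. The right side must lie in $\cV_{\rm par}$. By \ref{H5}, this constraint defines a manifold of dimension $\dim\cV_{\rm par}$, and $B$ is injective on its tangent spaces. So we have a regular ODE on this manifold.

An eigenvalue $\sigma$ of its linearization satisfies $\sigma B\xi=A\xi$ at the state $0$. Suppose $\sigma\neq0$ is imaginary. Pairing with $S\bar\xi$ and using \ref{H2} gives $B\xi=0$, so $A\xi=0$, contrary to $Be_1\ne0$. The eigenvalue $0$ is simple because $B_{11}(0)\neq0$. Thus there is a one-dimensional center manifold $P=\mathcal P(\varsigma;c,\mathsf f)$, of any prescribed finite smoothness, parametrized by the first component $\varsigma=P^1$. It contains the equilibria $\psi_\pm$, and $\p_\varsigma\mathcal P(0)=e_1$.

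When $(c,\mathsf f)=(0,f(0))$, the first component of the equation gives $\varsigma_z=\frac12\varsigma^2+O(\varsigma^3)$. For the parameters of our shock, we therefore have $\varsigma_z=(\varsigma-\psi^1_-)(\varsigma-\psi_+^1)\,g$, where $g$ is a regular function of $(\varsigma,\psi_\pm)$ with $g(0)=\frac12$. Write $\varsigma=\frac12(\psi^1_-+\psi^1_+)+\frac12(\psi_-^1-\psi^1_+)\theta$. By \eqref{eq:inv},
\[
\theta_z=\tfrac12\sqrt t\,(\theta^2-1)\bigl(1+\sqrt t\,g_1(t,\theta)\bigr),
\]
where $g_1$ and $t\p_tg_1$ are bounded together with their $\theta$-derivatives. Taking $\theta(0)=0$, we obtain $\theta=-\tanh(\sqrt t\,\tilde z/2)$ with $\tilde z=z(1+O(\sqrt t))$. Moreover $P-\psi_\pm=\sqrt t\,(\theta\pm1)(e_1+O(\sqrt t))$. Both expansions may be differentiated by $t\p_t$ and $t^{-1/2}\p_z$, and the lemma follows.
\end{proof}

In the late period, we now write $P$ for $P(t,y/\nu)$ and set $\pi=P-\psi_\pm$ for $\pm y>0$. At earlier times we set $P=\pi=0$.

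\section{The approximate solution}\label{sec:approx}

\subsection{Construction}
We first define $\psi^a$ for $|y|\le2$. In the early period, let $\tilde\psi=\psi^0+\varrho e_1$ and
\[
H=f(\tilde\psi)-f(\psi^0)-\nu B(\tilde\psi)\tilde\psi_y-\bigl(\tfrac12U^2-\tfrac12\cub^2-\nu U_y\bigr)e_1 .
\]
Then we set
\[
\psi^a=\tilde\psi+q,\qquad q=-\sum_{j\ge2}\lambda_j(0)^{-1}H^je_j .
\]
In the middle period, let $\phi^\circ=\phi$ and $\ell=\nu^{3/4}$. In the late period, let $\phi^\circ=\phi-\phi_\pm$ for $\pm y>0$, which is continuous, and let $\ell=\nu$. In both cases $\ell\ls\nu/\delta\le\delta^3$. Denoting mollification in $y$ at scale $\ell$ by a subscript, we set
\begin{equation}\label{eq:app}
\psi^a=Ue_1+(P-P_0e_1)+\phi^\circ_\ell=\psi^0+\pi+\varrho e_1+\omega,\qquad\omega=\phi_\ell^\circ-\phi^\circ .
\end{equation}
The first expression shows that $\psi^a$ is regular across $y=0$.

Finally, we multiply $\psi^a-\psi^0$ by a cutoff $\chi(y)$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $|y|\ge1$, this difference is $O(\nu/\delta)$ with its derivatives, and $O(\nu)$ in the early period. This region will be harmless. The derivatives of $\psi^a$ are supported in a fixed compact set.

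We have $|\p_y^k\phi_\ell^\circ|\ls\ell^{1-k}D^{-1}$ for $k\ge1$. So Proposition~\ref{prop:inv}, Lemmas~\ref{lem:Burgers} and~\ref{lem:profile}, and the bound on $H$ in the next proof give
\begin{gather}
|\psi^a-\psi^0-\pi|\ls\nu\delta^{-1}D^{-2},\qquad|\pi|\ls\delta E^2,\qquad \psi^a=Ue_1+O(D^2),\label{eq:s1}\\
\psi^a_y=U_ye_1+O(D^{-1}+\delta E\cL),\qquad|\psi^a_t|\ls D^{-1},\qquad\nu|\psi^a_{yy}|\ls\delta^{-1}+\delta\cL,\label{eq:s2}\\
\nu|U_y|+\sum_{k=1}^4\nu^k|\p_y^k\psi^a|\ls\nu(D^{-2}+E\cL).\label{eq:s3}
\end{gather}

\subsection{The residual}
Let $\p=\nu\p_y$ and $R=\psi^a_t+(A(\psi^a)-c)\psi^a_y-\nu(B(\psi^a)\psi^a_y)_y$. Define
\[
m_0=\delta D^{-4}+\delta^{-1}\cL,\qquad \cR=\nu\delta^{-2}m_0=\nu\delta^{-1}D^{-4}+\delta^{-1}E .
\]
We write $R_*$ for any nonnegative function with $\|R_*\|_{L^1}\ls\nu/\delta$ and $\|R_*\|_{L^\infty}\ls1/\delta$.

\begin{proposition}\label{prop:res}
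The residual is supported in a fixed compact set, and $\sum_{k\le2}\|\p^kR\|^2\ls\nu\delta^{-3}$. In the early period, $\|R\|\ls\nu|t|^{-5/4}$. In the middle and late periods,
\[
|R|\ls\cR+R_*,\qquad|R^1|\ls D\cR+R_* .
\]
\end{proposition}

\begin{proof}
It suffices to consider $|y|\le1$. By \ref{H4}, the first row and column of $A(0)$ vanish. The vectors $f''(0)(e_1,e_1)$ and $B(0)e_1$ have first component $1$.

\emph{The early period.}
The residual of $\tilde\psi$ is $H_y$. We have
\[
f(\tilde\psi)-f(\psi^0)=\tfrac12(U^2-\cub^2)f''(0)(e_1,e_1)+O(D^2\varrho),\qquad B(\tilde\psi)\tilde\psi_y=U_yB(0)e_1+O(D^{-1}).
\]
Thus $H=O(\nu D^{-2})$ and $H^1=O(\nu D^{-1})$. Each derivative in $t$ or $y$ costs $D^{-2}$ or $D^{-3}$. Since $H+A(0)q=H^1e_1$, we get $\p^kR=O(\nu D^{-4})$ for $k\le2$. This has $L^2$ norm $O(\nu\delta^{-5/2})$.

\emph{The middle period, $|y|\le2\ell$.}
Here $D\asymp\nu^{1/4}$, $\p_t\phi_\ell=O(1)$, and $\p_y^k\phi_\ell=O(\nu^{1/2}\ell^{-k})$. Substituting $\psi^a=Ue_1+\phi_\ell$ and using the equation for $U$, we find $R=O(\nu^{-1/4})$ and $R^1=O(1)$, as claimed.

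\emph{The remaining region.}
Call a term \emph{minor} if it is $O(D\cR+R_*)$. By \eqref{eq:inv},
\[
\omega=O(\nu\delta^{-1}D^{-1}),\qquad\omega_y=O(\cR+R_*),\qquad\omega_t\text{ and }\nu\p_y^2\phi_\ell^\circ\text{ are minor}.
\]
Indeed, the pointwise parts of the second line of \eqref{eq:inv} contribute $\ell D^{-4}$ to $\omega_y$, $\ell D^{-3}$ to $\omega_t$, and $\nu D^{-4}$ to $\nu\p_y^2\phi^\circ_\ell$. The measure $\mathfrak z$ contributes $R_*$. In the late period, so do the jumps of $\phi^\circ_y$ and $\phi^\circ_t$ at $y=0$, which are $O(1/\delta)$.

Let $b=\varrho e_1+\omega$, $n_0=U-P_0$, and $n=\psi^a-P=n_0e_1+\phi^\circ_\ell$. The equations for $\psi^0$ and $P$ give
\begin{align*}
R={}&\pi_t+b_t+[A(\psi^a)-A(P)]P_y+[A(\psi^a)-A(\psi^0)]\psi^0_y+(A(\psi^a)-c)b_y-\nu(B(\psi^a)n_y)_y\\
&-\nu\bigl([B(\psi^a)-B(P)]P_y\bigr)_y .
\end{align*}
The same calculation for Burgers gives
\begin{equation}\label{eq:Bid}
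0=\p_t\pi_0+\varrho_t+n_0\p_yP_0+(\pi_0+\varrho)\cub_y+U\varrho_y-\nu\p_y^2n_0 .
\end{equation}
We have $n_y=O(D^{-2})$, and in the late period
\[
|n_0|\ls\nu\delta^{-3}(1+|\zeta|),\qquad|\phi^\circ_\ell|\ls\nu\delta^{-2}(1+|\zeta|).
\]
With Lemma~\ref{lem:Burgers}, this shows that each of the six terms in \eqref{eq:Bid} is $O(\cR)$, and that the last term of $R$ is minor.

Compare the first six terms of $R$ with those of \eqref{eq:Bid}, in order. Freeze $f''$ and $B$ at $0$, and replace $\pi$, $P_y$, $\psi^0_y$, and $\psi^a$ by $\pi_0e_1$, $\p_yP_0\,e_1$, $\cub_ye_1$, and $Ue_1$. Each replacement gains a factor $D$, by Lemma~\ref{lem:profile}, \eqref{eq:inv}, and \eqref{eq:s1}. So up to minor terms, the first two terms of $R$ are those of \eqref{eq:Bid} times $e_1$. The next three are those of \eqref{eq:Bid} times $f''(0)(e_1,e_1)$, with the additional term $A(0)\omega_y$. The sixth is that of \eqref{eq:Bid} times $B(0)e_1$. Thus $R=O(\cR+R_*)$, and by \eqref{eq:Bid} its first component is minor.

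\emph{Derivatives.}
In the middle and late periods, we have for all $|y|\le1$
\[
R=P_t+n_t+\p_y\bigl\{f(P+n)-f(P)-cn-\nu B(P+n)(P+n)_y+\nu B(P)P_y\bigr\}.
\]
For $k=1,2$, the product rule gives
\[
|\p^kR|\ls|\p^kP_t|+\sum_{i=1}^3\bigl(|\p^in_t|+|\p^in_y|\bigr)+|n|\sum_{i=0}^3|\p^iP_y|+\nu(D^{-2}+\cL)|n_y|\ls\cR+R_* .
\]
Finally, $\|\cR\|^2+\|R_*\|^2\ls\nu\delta^{-3}$.
\end{proof}

\section{Nonlinear closure}\label{sec:closure}

\subsection{The error equation}
As in \cite[Section~8]{ACG2}, we use Serre's normal form \cite{Serre1,Serre2}. Let $\Pi$ be the orthogonal projection onto $\cV_{\rm par}$. Under \ref{H1} and \ref{H2}, the map $\Theta(\psi)=(1-\Pi)\psi+\Pi\nabla\eta(\psi)$ is a diffeomorphism onto its image, and $\Psi=\Theta(\psi^\nu)$ solves
\[
\Psi_t+\sA(\Psi)\Psi_x=\nu\sB(\Psi)\Psi_{xx}+\nu\mathsf Q(\Psi)(\Psi_x,\Psi_x),\qquad\sB=\Pi\sB\Pi,\quad\mathsf Q=\Pi\mathsf Q .
\]
There is a positive definite symmetric matrix $\sS(\Psi)$ commuting with $\Pi$ such that $\sS\sA$ is symmetric and $\langle\sS\sB\xi,\xi\rangle\ge c_0|\Pi\xi|^2$. A smooth solution exists locally in time. It continues as long as its values stay in a compact set and its difference from the data stays bounded in $H^2$. The matrices $\sA$ and $\sB$ are conjugate to $A$ and $B$ by $\Theta'$. We transport $l_j$ and $r_j$ accordingly, so $\lambda_j$ and $B_{jk}$ are unchanged.

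Let $X(t)$ be a shift that vanishes before the late period. We now write $\Psi(t,y)=\Theta(\psi^\nu(t,y+s+X))$, and we set $\Psi^a=\Theta(\psi^a)$, $V=\Psi-\Psi^a$, and $\mathsf R=\Theta'(\psi^a)R$. In this section, coefficients are evaluated at $\Psi^a$ unless an argument is shown. Then
\begin{equation}\label{eq:V}
V_t+(\sA-c)V_y-\nu\sB V_{yy}=F:=-(\sA'V)\Psi^a_y+\dot X\Psi^a_y-\mathsf R+\cN,
\end{equation}
where, for small $V$,
\begin{equation}\label{eq:N}
\begin{aligned}
|\cN|\ls{}&|V|\bigl(|V_y|+\nu|V_{yy}|\bigr)+|\dot X||V_y|+\nu|V_y|^2+|V|^2|\Psi^a_y|\\
&+\nu|\Psi^a_y||V_y|+\nu\bigl(|\Psi^a_{yy}|+|\Psi^a_y|^2\bigr)|V| .
\end{aligned}
\end{equation}
Let $V_j=l_jV$ and $V_\perp=(V_2,\dots,V_N)$. Define $\hat V_1=V_1-X\cub_y$, $\hat V_j=V_j$ for $j\ge2$, and $\mathbf V=|V|+|\hat V|$. Note that $\cub_y$ is continuous across the shock and $\|\cub_y\|^2\asymp1/\delta$. In the late period, we define the shift by the ODE
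\begin{equation}\label{eq:shift}
\dot X=\bar V-\frac X{2t},\quad X(t_1)=0,\qquad \bar V=\frac12\int W\hat V_1\,d\zeta,\quad W=\tfrac12\sech^2(\zeta/2).
\end{equation}
Here $\int W\,d\zeta=2$ and $\p_yP_0\,dy=-\delta W\,d\zeta$. At earlier times we set $\bar V=0$.

\subsection{The energy}
Fix $r>0$ such that for $j\ge2$, $|y|\le r$, and $t\ge-r$, the speed $\lambda_j-c$ is close to $\lambda_j(0)$. Let
\[
m=(D^{-5/2}+m_0)\mathbf 1_{|y|\le r},\qquad h=\int_0^ym,\qquad a_j=\exp(-h\sgn\lambda_j(0))\quad(j\ge2).
\]
Let $a_1=B_{11}^{-1}\exp(-t/\cub^2)$ in the late period and $a_1=1$ before. All these weights are Lipschitz and uniformly comparable to $1$, and $\nu m=o(1)$. We claim that
\begin{equation}\label{eq:weights}
L_ja_j\le-c_0m+C\beta\quad(j\ge2),\qquad|\p_ta_j|\ls\delta^{-2}\quad(j\ge1).
\end{equation}
The primitives of the two terms in $m_0$ are functions of $y/\delta^3$ and of $\zeta$. Hence $|h_t|\ls\delta^{-3/2}+\delta^{-2}|y|m_0$ for $|y|\le r$, and $|h_t|\ls\delta^{-3/2}$ otherwise. Also $|y|m_0\ls\min(1,\delta|y|^{-1/3})$. Separating the cases $|y|\le\epsilon\delta^2$ and $|y|\ge\epsilon\delta^2$, we find $|h_t|\le\epsilon m+C_\epsilon\delta^{-5/3}$. This proves \eqref{eq:weights}, since $m$ is bounded for $t\le-r$.

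Our compensating form is
\[
\sK(\xi,\xi')=\sum_{j>k}\frac{a_jB_{jk}+a_kB_{kj}}{\lambda_k-\lambda_j}\,(l_j\xi)(l_k\xi'),
\]
and $\sK^1$ denotes the same form with all $a_j=1$. It is important that $\sK$ does not involve $l_1\xi$. Define
\begin{align*}
\cE_0&=\frac12\int\sum_ja_j\hat V_j^2+\frac{X^2}{4e\delta}+\int\sK(V,\p V),\\
\cE_1&=\frac12\int\sum_j(l_j\p V)^2+\int\sK^1(\p V,\p^2V),\qquad\cE_2=\frac12\int\langle\sS(\Psi)\p^2V,\p^2V\rangle,
\end{align*}
and $\cE=\cE_0+M_1\cE_1+M_2\cE_2$ with constants $1\ll M_1\ll M_2$. Then
\begin{equation}\label{eq:coercive}
\cE\asymp\|\mathbf V\|^2+\|\p V\|^2+\|\p^2V\|^2+X^2/\delta,\qquad\cE\ge\frac12\int a_1\hat V_1^2 .
\end{equation}
The dissipation is
\[
\cD_0=\nu\|V_y\|^2+\int m|V_\perp|^2+\delta\bar V^2+\frac{X^2}{\delta^3},\qquad\cD=\cD_0+\nu^{-1}\bigl(\|\p^2V\|^2+\|\Pi\p^3V\|^2\bigr).
\]

We work under the bootstrap assumption
\begin{equation}\label{eq:boot}
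\cE\le K\nu^2/\max(-t,\nu^{1/2}),
\end{equation}
where $K\ge1$ and $\nu$ is small depending on $K$. Let $\mathfrak a=\sum_{k=1}^3|\p^k\Psi^a|$ and $\varepsilon=K^{1/2}\nu^{1/4}+\delta^2\mathbf 1_{t\ge t_1}$. By \eqref{eq:s2}, \eqref{eq:s3}, and Sobolev embedding,
\begin{equation}\label{eq:small}
\mathbf V+|\p V|+|\dot X|+(\cE/\nu)^{1/2}\ls K^{1/2}\nu^{1/4},\qquad\mathfrak a+\nu|\Psi_t^a|\ls\varepsilon=o(1).
\end{equation}

\begin{lemma}\label{lem:layer}
In the late period,
\begin{gather}
\frac12\int|\p_yP_0|\,\hat V_1^2\le\frac\nu2\|\p_y\hat V_1\|^2+\delta\bar V^2,\label{eq:Poincare}\\
\int\cL\mathbf V^2+\nu\|\hat V_y\|^2+\delta\dot X^2\ls\cD+\cE .\label{eq:layer}
\end{gather}
\end{lemma}

\begin{proof}
Legendre's inequality states that $\int_{-1}^1(g-\bar g)^2\,d\theta\le\frac12\int_{-1}^1(1-\theta^2)g_\theta^2\,d\theta$, where $\bar g$ is the mean of $g$. With $\theta=\tanh(\zeta/2)$, it reads $\int W(\hat V_1-\bar V)^2\,d\zeta\le\int(\p_\zeta\hat V_1)^2\,d\zeta$. This is \eqref{eq:Poincare}.

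Next, $|\hat V_1-\bar V|^2\ls(1+|\zeta|)\int(\p_\zeta\hat V_1)^2\,d\zeta$, and $\cL\ls\delta m+1$. Hence $\int\cL\mathbf V^2\ls\cD+\cE+\nu\|\hat V_y\|^2$. On the other hand,
\begin{equation}\label{eq:hatVy}
\p_y\hat V_j=l_jV_y+O\bigl(|\Psi^a_y||V|+|X|D^{-5}\bigr),\qquad\nu|\Psi^a_y|^2\ls1+\delta^2\cL .
\end{equation}
So $\nu\|\hat V_y\|^2\ls\cD+\cE+\delta^2\int\cL\mathbf V^2$, and we absorb the last term. The bound on $\dot X$ follows from \eqref{eq:shift}.
\end{proof}

\subsection{Derivative estimates}
Let $\cF^2=\cE+\varepsilon\cD+\nu^2\delta^{-3}$. Then $\varepsilon\cD\ls\cF\cD^{1/2}$. By \eqref{eq:s3}, \eqref{eq:layer}, and Proposition~\ref{prop:res},
\begin{equation}\label{eq:F}
\nu^{-1}\|\mathfrak aV\|^2+\nu^{-1}\|\mathfrak a\|^2\dot X^2+\nu\sum_{k\le2}\|\p^k\mathsf R\|^2\ls\cF^2 .
\end{equation}
Each term of $\nu F$ or $\nu\p F$ is bounded by $\mathfrak a(|V|+|\dot X|)$, by $\nu(|\mathsf R|+|\p\mathsf R|)$, or by $\varepsilon(|\p V|+|\p^2V|+|\Pi\p^3V|)$. Thus $\nu\|F\|^2+\nu\|\p F\|^2\ls\cF^2$.

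Suppose $v_t+(\sA-c)v_y=\nu\sB v_{yy}+G$. Integration by parts gives
\begin{equation}\label{eq:comp}
\begin{aligned}
\frac d{dt}\,\nu\!\int\sK(v,v_y)={}&\nu\int\sum_{j\ne k}a_jB_{jk}(l_jv_y)(l_kv_y)+\nu\int\bigl(\sK_t(v,v_y)-\sK_y(v,v_t)\bigr)\\
&+O\bigl(\nu\|v_y\|\,(\nu\|\Pi v_{yy}\|+\|G\|)\bigr).
\end{aligned}
\end{equation}
The first term will cancel the off-diagonal part of the diffusion.

\begin{lemma}\label{lem:high}
We have
\begin{align*}
\dot\cE_1+c_0\nu^{-1}\|\p^2V\|^2&\le C_0\nu^{-1}\|\Pi\p^3V\|^2+C\cF\cD^{1/2},\\
\dot\cE_2+c_0\nu^{-1}\|\Pi\p^3V\|^2&\le C\cF\cD^{1/2},
\end{align*}
where $c_0$ and $C_0$ do not depend on $T_1$, $M_1$, or $M_2$.
\end{lemma}

\begin{proof}
The function $v=\p V$ solves the equation above with $G=\p F+O(\mathfrak a)(|V_y|+\nu|V_{yy}|)$, so $\nu\|G\|^2\ls\cF^2$. Apply $l_j$, multiply by $l_jv$, and integrate. Terms in which a derivative falls on a coefficient are $O(\varepsilon\cD)$ by \eqref{eq:small}. The diffusion yields $-\nu\int\sum_{j,k}B_{jk}(l_jv_y)(l_kv_y)$. After adding \eqref{eq:comp} for $\sK^1$, only the terms $j=k$ remain, and these are coercive. Young's inequality gives the first bound.

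For the second, write
\[
V_t+(\sA(\Psi)-c-\dot X)V_y=\nu\sB(\Psi)V_{yy}+F_1+F_2,\qquad F_1=-(\sA(\Psi)-\sA)\Psi^a_y+\dot X\Psi^a_y-\mathsf R .
\]
Here $F_2=\Pi F_2$ consists of $\nu(\sB(\Psi)-\sB)\Psi^a_{yy}$ and the difference of the $\mathsf Q$ terms. As above, $\nu\|\p^2F_1\|^2+\nu\|\p F_2\|^2\ls\cF^2$. Apply $\p^2$ and pair with $\sS(\Psi)\p^2V$. Since $\sS\sA$ is symmetric, the transport terms and their commutators are $O(\varepsilon\cD)$. In the terms containing $\sB$ and $F_2$ we integrate by parts once. These take values in the range of $\Pi$, so the third derivatives that appear are all $\Pi\p^3V$. They contribute at most $-c_0\nu^{-1}\|\Pi\p^3V\|^2+C\cF\cD^{1/2}$.

It remains to treat $\p_t\sS(\Psi)$. The equation for $\Psi$ gives $\nu|\Psi_t|\ls\varepsilon+|\Pi\p^2V|$, and $\|\Pi\p^2V\|_{L^\infty}^2\ls\cD$. So this term is $O(\varepsilon\cD+(\cE/\nu)^{1/2}\cD)=O(\varepsilon\cD)$.
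\end{proof}

\subsection{The weighted estimate}

\begin{lemma}\label{lem:low}
Given $\epsilon>0$, if $T_1$ is large, $\tau$ is small, and $\nu$ is small, then
\[
\dot\cE_0+c_0\cD_0\le C_0\nu^{-1}\|\p^2V\|^2+\epsilon\cD+C_\epsilon(\beta+\nu^{-3}\cE^2)\cE+\mathcal S .
\]
Here $\mathcal S=|t|^{-1}\cE+C_\epsilon\nu^2|t|^{-5/3}$ in the early period, and $\mathcal S=C_\epsilon\nu^{3/2}\beta$ afterward. The constants $c_0$ and $C_0$ do not depend on $\epsilon$, $T_1$, $M_1$, or $M_2$.
\end{lemma}

\begin{proof}
Call a term \emph{admissible} if it is at most $\epsilon\cD+C_\epsilon\beta\cE$ for any prescribed $\epsilon$. Let $\Upsilon$ denote any function of the form $O(\beta)+o(1)\cL$. The following are admissible:
\begin{equation}\label{eq:adm}
\int|\Upsilon|\mathbf V^2,\qquad\int(D^{-2}+\cL)\mathbf V|V_\perp|,\qquad\nu\bigl\|(D^{-3}+|\Psi^a_y|)\mathbf V+m|V_\perp|\bigr\|^2 .
\end{equation}
For the first, use \eqref{eq:layer}. For the second, use
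\[
D^{-2}\mathbf V|V_\perp|\le\epsilon D^{-5/2}|V_\perp|^2+C_\epsilon D^{-3/2}\mathbf V^2,\qquad\cL\mathbf V|V_\perp|\le\delta^{1/2}\bigl(\cL\mathbf V^2+\delta^{-1}\cL|V_\perp|^2\bigr).
\]
For the third, use $\nu D^{-6}\ls\beta$, \eqref{eq:hatVy}, and $\nu m=o(1)$. The product of $\cD^{1/2}$ with the square root of an admissible term is admissible. In particular, $\cF\cD^{1/2}$ is admissible up to $C_\epsilon\nu^2\delta^{-3}$, which we include in $\mathcal S$.

\emph{Step 1: Diagonal form.}
By \eqref{eq:V},
\begin{equation}\label{eq:Vj}
L_jV_j+\sum_k\Gamma_{jk}V_k=l_j\bigl(\nu\sB V_{yy}+\dot X\Psi^a_y+\cN-\mathsf R\bigr),
\end{equation}
where $\Gamma_{jk}=l_j(\sA'r_k)\Psi^a_y-(L_jl_j)r_k=O(D^{-2}+\cL)$. We multiply by $a_j\hat V_j$, sum, and integrate. By \eqref{eq:s2}, both $\Psi^a_y-U_yr_1$ and $L_1\Psi^a$ are $O(D^{-1}+\delta\cL)$. Since $l_1(\sA'r_1)r_1=\lambda_1'r_1=1+O(D)$, it follows that $\Gamma_{11}$ and $\p_y\lambda_1$ have the form $U_y+\Upsilon$. In the middle period they are $O(\beta)$. In the other two, Lemma~\ref{lem:Burgers} gives
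\begin{equation}\label{eq:Gamma}
\Gamma_{11},\ \p_y\lambda_1=\cub_y+\p_yP_0+\Upsilon,\qquad\lambda_1-c=\cub+D^3\Upsilon .
\end{equation}

\emph{Step 2: Diffusion.}
By \eqref{eq:hatVy} and \eqref{eq:adm}, the diffusion contributes $-\nu\int\sum_{j,k}a_jB_{jk}(l_jV_y)(l_kV_y)$ up to admissible terms. We add \eqref{eq:comp} with $v=V$. The term with $\sK_t$ is admissible because $\nu|\sK_t|^2\ls\nu\delta^{-4}\le1$. The term with $\sK_y$ is handled by \eqref{eq:adm}, because
\[
|\sK_y(V,\cdot)|\ls(D^{-3}+|\Psi^a_y|)|V|+m|V_\perp|,\qquad\nu\|V_t\|^2\ls\cD+\cF^2 .
\]
We are left with
\begin{equation}\label{eq:diag}
-\nu\int\sum_ja_jB_{jj}(l_jV_y)^2+C\nu^2\|V_y\|\|V_{yy}\| .
\end{equation}

\emph{Step 3: Transverse components.}
For $j\ge2$, \eqref{eq:weights} produces $-c_0\int mV_j^2$. The terms containing $\p_y\lambda_j$, or $\Gamma_{jk}$ with $(j,k)\ne(1,1)$, are admissible by \eqref{eq:adm}.

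\emph{Step 4: The shocking component.}
The coefficient of $\hat V_1^2$ in the energy identity is
\[
\tfrac12L_1a_1+a_1\bigl(\tfrac12\p_y\lambda_1-\Gamma_{11}\bigr).
\]
In the middle period it is $O(\beta)$. In the early period it equals $\frac12\dist^{-2}+O(\beta)$, and $\dist^2\ge|t|$. By \eqref{eq:coercive}, this accounts for the term $|t|^{-1}\cE$ in $\mathcal S$.

Now consider the late period. By \eqref{eq:cubic} and \eqref{eq:Gamma}, $L_1\log a_1=-\cub^{-2}+\Upsilon$. Since $\cub^{-2}\ge2\dist^{-2}$, this outweighs the outer compression, and the coefficient is at most $\frac12a_1|\p_yP_0|+\Upsilon$. Also $a_1\p_yP_0=e^{-1}\p_yP_0+o(1)\cL$. By \eqref{eq:Poincare}, the contribution is therefore at most
\begin{equation}\label{eq:bad}
\frac\nu{2e}\|l_1V_y\|^2+\frac1e\,\delta\bar V^2
\end{equation}
plus admissible terms. As $a_1B_{11}\ge1/e$, the first part is at most half of the term $j=1$ in \eqref{eq:diag}.

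Rewriting \eqref{eq:Vj} in terms of $\hat V_1$ adds $-\dot X\cub_y-X(L_1+\Gamma_{11})\cub_y$ to its right side. By \eqref{eq:cubic} and \eqref{eq:Gamma},
\[
(L_1+\Gamma_{11})\cub_y=\cub_y\p_yP_0+D^{-2}\Upsilon=-\frac1{2t}\p_yP_0+D^{-2}\Upsilon .
\]
The error is admissible because $|X|D^{-2}\ls\mathbf V$. For every $j$, the function $l_j\Psi^a_y-\delta_{j1}(\cub_y+\p_yP_0)$ is the sum of $o(1)\cL$ and a function of $L^2$ norm $O(1+\nu\delta^{-9/2})=O(\sqrt{\delta\beta})$. By \eqref{eq:layer}, its product with $\dot X\hat V_j$ has an admissible integral. The only remaining term involving the shift is
\[
\Bigl(\dot X+\frac X{2t}\Bigr)\int a_1\hat V_1\,\p_yP_0=-\frac2e\,\delta\bar V^2+\text{admissible terms},
\]
by \eqref{eq:shift}. Finally,
\[
\frac d{dt}\frac{X^2}{4e\delta}=\frac1{4e}\Bigl(\frac{2X\bar V}\delta-\frac{3X^2}{2\delta^3}\Bigr)\le\frac1{2e}\,\delta\bar V^2-\frac{X^2}{4e\delta^3}.
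\]
Together with \eqref{eq:bad}, these leave $-\frac1{2e}\delta\bar V^2-\frac1{4e}X^2\delta^{-3}$. Applying Young's inequality in \eqref{eq:diag}, we have now obtained $-c_0\cD_0+C_0\nu^{-1}\|\p^2V\|^2$.

\emph{Step 5: Nonlinear terms.}
We multiply \eqref{eq:N} by $\mathbf V$ and integrate. Since $\|V\|_{L^\infty}^2\ls\cE^{1/2}(\cD/\nu)^{1/2}$, the first term gives
\[
C\nu^{-3/4}\cE^{3/4}\cD^{3/4}\le\epsilon\cD+C_\epsilon\nu^{-3}\cE^3 .
\]
The second gives $O((\cE/\nu\delta)^{1/2})(\cD+\cE)$, and $\cE/(\nu\delta)\le K\nu^{1/4}$. The third is $O(\varepsilon\cD)$. The fifth is handled by \eqref{eq:adm}. The fourth and sixth have the form $\int|\Upsilon|\mathbf V^2$, by \eqref{eq:s2}, \eqref{eq:small}, and $\nu^{1/4}D^{-2}\le\nu^{1/6}\beta$.

\emph{Step 6: The residual.}
In the early period, $\|R\|\cE^{1/2}\ls\beta\cE+\nu^2|t|^{-5/3}$. Afterward, $l_1\mathsf R=R^1+O(D|R|)$. So by Proposition~\ref{prop:res}, there is a function $\tilde R$ with
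\[
|l_1\mathsf R|\le\tilde R,\qquad|\mathsf R|\ls\nu\delta^{-2}m+\tilde R,\qquad\|\tilde R\|_{L^1}\ls\nu\delta^{-5/4}.
\]
Because $\int m\ls1$, we have $\int\nu\delta^{-2}m|V_\perp|\le\epsilon\cD+C_\epsilon\nu^2\delta^{-4}$. By \eqref{eq:layer},
\[
\int\tilde R\,|\hat V|\ls\nu^{3/4}\delta^{-5/4}\cE^{1/4}(\cD+\cE)^{1/4}\le\epsilon(\cD+\cE)+C_\epsilon\delta^{-5/3}\bigl(\cE+\nu^{3/2}\bigr).
\]
Both bounds have the required form.
\end{proof}

\begin{proposition}\label{prop:energy}
There are $T_1$, $\tau$, and $\bar\nu$ such that for $\nu\le\bar\nu$, the solution exists on $[t_0,\tau]$ and
\[
\sup_{[t_0,\tau]}\cE+\int_{t_0}^\tau\cD\,dt\ls\nu^{3/2}.
\]
\end{proposition}

\begin{proof}
Choose $M_1$ and then $M_2$ large enough to absorb the terms containing $C_0$ in Lemmas~\ref{lem:low} and~\ref{lem:high}. Then choose $\epsilon$, $T_1$, and an upper bound for $\tau$ so that within each period
\[
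\dot\cE+c_0\cD\le C(\beta+\nu^{-3}\cE^2)\cE+\mathcal S .
\]
The constants here do not depend on $K$. By \eqref{eq:boot},
\[
\int_{t_0}^\tau\nu^{-3}\cE^2\,dt\ls K^2(\nu^{1/2}+\tau),
\]
which is bounded if $K^2\tau\le1$ and $\nu$ is small.

Initially $\cE\ls\nu^2$. In the early period, we multiply by $|t|$ to remove the term $|t|^{-1}\cE$. Gr\"onwall's inequality gives $|t|\cE+\int|t|\cD\ls\nu^2$. Hence $\cE+\int\cD\ls\nu^{3/2}$ at $t=-\nu^{1/2}$.

At $t=-\nu^{1/2}$ and $t=t_1$, the definition of $\psi^a$ changes. The jumps consist of $q$, the mollification errors $\omega$, and $\pi-\pi_0e_1$. Each of these is $O(\nu^{3/4})$ in $L^2(|y|\le2)$. On either side of these times, $\|\mathfrak a\|\ls\nu^{7/8}$. So $\cE$ changes by at most a bounded factor and $O(\nu^{3/2})$.

In the middle and late periods $\int\mathcal S\,dt\ls\nu^{3/2}$, and Gr\"onwall's inequality again applies. We obtain the proposition, as well as \eqref{eq:boot} with a constant $K_0$ independent of $K$. Take $K=2K_0$, then $\tau\le K^{-2}$, and then $\bar\nu$ small. The bootstrap and the continuation criterion complete the proof.
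\end{proof}

\section{The shift and the inviscid limit}\label{sec:limit}

\subsection{Locating the shock}
We may decrease $\tau$ further in this section.

\begin{proposition}\label{prop:shift}
We have $|X|\ls\nu/\delta$.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:energy} gives $|X|\ls\nu^{3/4}\delta^{1/2}$, which suffices when $\delta\le\nu^{1/6}$. For larger $\delta$ we use conservation.

\emph{Step 1: A primitive.}
Let $\Phi^\nu$ and $\Phi^0$ be the continuous potentials with equal initial values such that, in the original coordinates,
\[
\Phi^\nu_x=\psi^\nu,\qquad\Phi^\nu_t=-f(\psi^\nu)+\nu B(\psi^\nu)\psi^\nu_x,
\]
and likewise for $\nu=0$. In this proof, $A$, $l_j$, $r_j$, and $L_j$ refer to $\psi^0(t,y)$. Let $\psi(t,y)=\psi^\nu(t,y+s+X)$, $\Delta=\psi-\psi^0$, and
\[
Y^\circ=\Phi^\nu(t,y+s+X)-\Phi^0(t,y+s)-X\psi^0 .
\]
Then $[Y^\circ]=-X[\psi^0]$. Away from the shock, $Y^\circ_y=\Delta-X\psi^0_y$ and
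\[
Y^\circ_t+(A-c)Y^\circ_y=\cG:=\nu B(\psi)\psi_y+\dot X\Delta-\bigl(f(\psi)-f(\psi^0)-A\Delta\bigr).
\]
The viscous term generates a logarithm, which we subtract. Let $\Lambda=\chi(y)\log(\dist^2+\nu^{1/2})$, which is continuous across the shock. Set $Y=Y^\circ-\nu\Lambda r_1$ and $Y_j=l_jY$. Then $Y(t_0)=O(\nu)$ has compact support, and
\begin{equation}\label{eq:Y}
L_jY_j=(L_jl_j)Y+\cG_j,\qquad\cG_j=l_j\cG+\nu\Lambda(L_jl_j)r_1-\delta_{j1}\nu L_1\Lambda .
\end{equation}
By \eqref{eq:inv}, $L_1l_1=O(1)$ and $L_jl_j=O(\dist^{-2})$. At the shock, \eqref{eq:RH} gives the transmission conditions
\begin{equation}\label{eq:trans}
\bar l_j[Y]=-\nu\Lambda\,\bar l_j[r_1]=O(\nu)\quad(j\ge2),\qquad\text{so}\qquad|[Y_j]|\ls\sqrt t\,|Y_\pm|+\nu .
\end{equation}

\emph{Step 2: The source.}
For $|y|\le1$, both $L_1\Lambda$ and $l_1B(\psi^a)\psi^a_y$ equal $-(\dist^2+\nu^{1/2})^{-1}+O(\beta+\cL)$. This follows from \eqref{eq:cubic}, \eqref{eq:s2}, and Lemma~\ref{lem:Burgers}. Moreover, $|\Delta|\ls|V|+\nu\delta^{-1}D^{-2}+\delta E^2$ by \eqref{eq:s1}. So we can write $\cG_j=\cG_j'+\cG_j''$, where $\cG'$ is supported in a fixed compact set and
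\[
|\cG_1'|\ls\nu(\beta+\cL),\qquad|\cG'_j|\ls\nu(\dist^{-5/2}+\cL)\quad(j\ge2),\qquad|\cG''|\ls\nu|V_y|+|V|^2+|\dot X||\Delta| .
\]
Proposition~\ref{prop:energy} gives $\|V\|\ls\nu^{3/4}$, $\|V_y\|_{L^2_{t,y}}\ls\nu^{1/4}$, $\int|\dot X|\,dt\ls\nu^{3/4}$, and $\|\Delta\|\ls\nu^{1/2}$. Using $\||V|^2\|\ls\|V\|^{3/2}\|V_y\|^{1/2}$, we find
\[
\int\|\cG''\|\,dt\ls\nu^{5/4}.
\]

We claim that $\int|\cG'_j|\,dt\ls\nu$ along every backward $L_j$-characteristic. For a characteristic ending at time $t>0$, we have $\nu\cL\ls\min(t,\nu^2/y^2)$ along it. If $j\ge2$, the claim follows from transversality near the origin and $\dist^{-5/2}\ls|y|^{-5/6}$. If $j=1$, the characteristic has speed $\gtrsim\sqrt t$ near the origin at positive times, as in Step~3 of the proof of Proposition~\ref{prop:inv}. So $|y|\gtrsim\sqrt t\,(t-t')$ at time $t'$, and again $\int\nu\cL\,dt'\ls\nu$.

\emph{Step 3: Two linear estimates.}
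Let $Y'$ solve \eqref{eq:Y} with source $\cG'$, and with the same initial values and transmission data as $Y$. We construct it by iteration along characteristics in the norm $\sup e^{-Mt}|Y'|$. The coefficients $L_jl_j$ are uniformly integrable along the respective characteristics, and the coupling in \eqref{eq:trans} is $O(\sqrt\tau)$. So the iteration contracts for large $M$ and small $\tau$, and $|Y'|\ls\nu$.

The difference $Y''=Y-Y'$ has source $\cG''$ and homogeneous data. We estimate it in $L^2$. For $t\le-r$, the coefficients are bounded. For $t\ge-r$, we give $Y_1''$ the weight $1$, and $Y_j''$ the weight \eqref{eq:Goodman}, extended as a constant on each side of $[-r,r]$. Since $\p_y\lambda_1=-\dist^{-2}+O(\dist^{-1})$, the first component produces the good term $-c_0\int\dist^{-2}(Y_1'')^2$ near the origin. For large $M$ and small $r$, this term and the weights absorb the coupling $\dist^{-2}|Y''||Y''_\perp|$. At the shock, the boundary terms are at most
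\[
-c_0\sqrt t\,|Y''_{1\pm}|^2-c_0|Y''_{\perp\pm}|^2+Ct|Y''_\pm|^2\le0,
\]
by the Lax inequalities and \eqref{eq:trans}. Hence $\|Y''\|\ls\nu^{5/4}$.

\emph{Step 4: Traces.}
Suppose $\delta\ge\nu^{1/6}$. We average over the intervals $I_\pm$ of length $\nu^{1/2}\le\delta^3$ on either side of the shock:
\[
|Y_\pm|\ls\sup|Y'|+\nu^{-1/4}\|Y''\|+\int_{I_\pm}|Y_y|\,dy .
\]
Here $|Y_y|\ls|V|+\delta E^2+\nu\delta^{-3}+|X|\delta^{-2}$. With $|X|\ls\nu^{3/4}\delta^{1/2}$, each term has integral $O(\nu)$ over $I_\pm$. Therefore $\delta|X|\ls|[Y]|+\nu\delta|\Lambda(t,0)|\ls\nu$.
\end{proof}

\subsection{Inviscid limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:energy} gives existence and $\|V\|_{L^\infty}\ls\nu^{1/4}$. By \eqref{eq:s1},
\[
\psi^\nu(t,y+s+X)=\psi^0(t,y)+\pi+O(\nu^{1/4}).
\]
For $t\le t_1$ we have $X=\pi=0$. When $0<t\le t_1$, the profile of Lemma~\ref{lem:profile} is within $C\sqrt t\ls\nu^{1/4}$ of both end states. So the theorem holds for $t\le t_1$.

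For $t\ge t_1$, write $\psi^0+\pi=g+P$, where $g=\psi^0-\psi_\pm$ has Lipschitz constant $O(\delta^{-2})$ in $y$. By Proposition~\ref{prop:shift}, $|g(y+X)-g(y)|\ls\nu\delta^{-3}\le\nu^{1/4}$. This proves \eqref{eq:composite}. The bound \eqref{eq:pointwise} then follows from Lemma~\ref{lem:profile} and $\delta|X|/\nu\ls1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Lp}]
At the point $x=y+s+X$, \eqref{eq:s1} and Proposition~\ref{prop:shift} give
\[
|\psi^\nu-\psi^0|\ls|V|+\nu\delta^{-1}D^{-2}+\delta E^2+\delta\mathbf 1_{|y|\le|X|}.
\]
The right side is $O(\nu^{1/2})$ in $L^2(\R)$, $O(\nu^{3/4})$ in $L^{4/3}_{\rm loc}$, and $O(1)$ in $L^\infty$. The upper bounds follow by interpolation.

For the lower bounds, note that $|\psi^\nu_x|\ls1/\nu$, while $\psi^0(\tau,\cdot)$ has a jump of fixed size. So on one side of $s(\tau)$, we have $|\psi^\nu-\psi^0|\gtrsim1$ on an interval of length $\asymp\nu$.
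\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:univ}]
Fix $T\ge1$ and consider $|t|\le2T\nu^{1/2}$, with constants now depending on $T$. Here $\varepsilon\ls\nu^{1/4}$, so $\int\cF^2\,dt\ls\nu^{7/4}$. For large $M$, let $\cE_{\rm hi}=\cE_1+M\cE_2$. Then $\cE_{\rm hi}\asymp\|\p V\|^2+\|\p^2V\|^2\ls\nu\cD$, and Lemma~\ref{lem:high} gives $\dot\cE_{\rm hi}\le C\cF\cD^{1/2}$.

By Proposition~\ref{prop:energy}, $\cE_{\rm hi}\ls\nu^2$ at some time in $[-2T\nu^{1/2},-T\nu^{1/2}]$, and $\int\cF\cD^{1/2}\,dt\ls\nu^{13/8}$. At the two times where $\psi^a$ is redefined, $\cE_{\rm hi}$ changes by at most a bounded factor and $O(\nu^{7/4})$. Hence for $|t|\le T\nu^{1/2}$,
\[
\|V\|_{L^\infty}^2\ls\nu^{-1}\|V\|\,\|\p V\|\ls\nu^{9/16}.
\]
On compact sets of the rescaled variables, $\psi^a=Ue_1+O(\nu^{1/2})$ and $|s|+|X|\ls\nu^{7/8}$. The convergence follows.

Finally, $\nu^{-1/4}\psi^0(0,\nu^{3/4}Z)\to-Z^{1/3}e_1$, and this differs from the smooth function $\mathcal U(0,Z)e_1$. So $\|\psi^\nu(0)-\psi^0(0)\|_{L^\infty}\gtrsim\nu^{1/4}$.
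\end{proof}

\end{document}
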